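\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\vd}{\operatorname{vd}}
\newcommand{\br}{\operatorname{br}}

\begin{document}
\title{Vertical Decompositions of Hyperplane Arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the vertical decomposition of an arrangement of $n$ hyperplanes in $\R^d$ has worst-case size $n^{d+o(1)}$ if and only if $d\le5$. For $d\ge5$ we improve the upper bound from $O(n^{2d-4})$ to $O(n^{2d-5}\log^2n)$, which is tight up to the logarithmic factor in dimensions five and six. We also show that a single convex polytope with $n$ facets can require $\Omega(n^{2d-12})$ prisms.
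\end{abstract}
\maketitle

\section{Introduction}
Divide-and-conquer arguments about $n$ hyperplanes in $\R^d$ usually begin by cutting the cells of their arrangement into pieces of bounded complexity. The two standard ways to do this are the bottom-vertex triangulation and the vertical decomposition of Chazelle, Edelsbrunner, Guibas and Sharir \cite{cegs}. A prism of the vertical decomposition is determined by only $2d$ hyperplanes, against roughly $d^2/2$ for a simplex of the triangulation. This advantage has been used for point location \cite{ehks} and for $k$-SUM \cite{es}. However, while the triangulation has $O(n^d)$ simplices, the number of prisms has been understood only up to dimension four.

Let $V_d(n)$ be the maximum number of prisms. Counting cells gives $V_d(n)=\Omega(n^d)$, which is tight for $d\le3$. Guibas, Halperin, Matou\v sek and Sharir \cite{ghms} proved $V_4(n)=O(n^4\log n)$. Koltun \cite{klin} removed the logarithm and obtained $V_d(n)=O(n^{2d-4})$ for $d\ge4$, which has remained the best upper bound (see \cite{ehks}). Up to a factor $n^\varepsilon$, it is also the best bound known for general algebraic surfaces \cite{kalg,aes26}. This exponent has long been suspected to be far too large \cite{aes}, and for each $d\ge5$ it has been open whether $V_d(n)=O(n^{d+\varepsilon})$ for all $\varepsilon>0$.

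In this article, we answer that question in every dimension. Our starting point is Anderson's dimension induction for distal cell decompositions \cite[Theorem 3.1]{anderson}, which abstracts the construction of \cite{cegs}. There one fixes the parameters defining a one-dimensional cell, and treats the conditions for that cell to be uncrossed as a new family in one variable fewer. Over $\R$, each variable costs two parameters, and a saving in any one dimension passes to all higher ones. We use this in both directions. For the upper bound, we supply a new base case in dimension five. For the lower bounds, we design hyperplanes so that the new family is again a hard instance, for many choices of the parameters.

\subsection{Main Results}
Our main theorem is the following.

\begin{thm}\label{main}
The function $V_d(n)$ satisfies the bounds in the last two columns of this table, up to constant factors depending on $d$.
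\begin{center}
\def\arraystretch{1.3}
\begin{tabular}{|c|c|c|c|}
\hline
$d$ & Previous range & Lower bound & Upper bound\\ \hline
$5$ & $n^5$ to $n^6$ & $n^5$ & $n^5\log^2n$\\ \hline
$6$ & $n^6$ to $n^8$ & $n^7$ & $n^7\log^2n$\\ \hline
$\ge7$ & $n^d$ to $n^{2d-4}$ & $n^{\lfloor 3d/2\rfloor-2}+n^{2d-12}$ & $n^{2d-5}\log^2n$\\ \hline
\end{tabular}
\end{center}
In particular, $V_d(n)=O(n^{d+\varepsilon})$ for all $\varepsilon>0$ if and only if $d\le5$. The upper bounds hold for all arrangements, and the lower bounds are attained in general position.
\end{thm}
\begin{proof}
Theorem \ref{five} gives the upper bound in dimension five, and Theorem \ref{induction} extends it to higher dimensions. The lower bounds are Theorems \ref{tubes} and \ref{polytope}.
\end{proof}

In high dimensions, nearly all of this complexity can occur in one cell. Let $W_d(n)$ be the maximum number of prisms for a convex polytope in $\R^d$ with at most $n$ facets. Such a polytope has only $O(n^{\lfloor d/2\rfloor})$ faces.

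\begin{thm}[Theorems \ref{induction}, \ref{five} and \ref{polytope}]
For $d\ge5$ we have $W_d(n)=O(n^{2d-6})$, and for $d\ge7$ we have $W_d(n)=\Omega(n^{2d-12})$.
\end{thm}

Finally, in Section \ref{coords} we show that the lower bounds for arrangements cannot be avoided by a good choice of coordinates. We do not determine the exact exponent of $V_d(n)$ for $d\ge7$.

\section{Preliminaries}
In this section, we define the vertical decomposition and collect the facts about polytopes that we will use. Implied constants depend only on the dimension unless we say otherwise.

A \emph{polyhedron} is a nonempty open subset of $\R^d$ defined by finitely many strict affine inequalities, and a \emph{polytope} is a bounded polyhedron. Its faces are those of its closure. We write $N_j(P)$ for the number of $j$-dimensional faces of $P$, and $N(P)$ for the total number of faces. The \emph{cells} of a finite set $H$ of hyperplanes are the components of $\R^d\setminus\bigcup H$.

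Write $x=(x_1,x')$ and $\pi(x)=x'$, and call the $x_1$-direction \emph{vertical}. We identify a non-vertical hyperplane with the affine function of $x'$ whose graph it is.

\begin{defn}
Let $P\subseteq\R^d$ be a polyhedron, with $d\ge1$. Then
$$P=\Big\{x: x'\in\pi(P),\ \max_a a(x')<x_1<\min_b b(x')\Big\},$$
where $a$ and $b$ range over the hyperplanes of the lower and upper facets of $P$. If there are none, we use $a=-\infty$ or $b=+\infty$.
\begin{itemize}
\item Let $P_{a,b}$ be the set of $x'\in\pi(P)$ at which the maximum is attained only by $a$ and the minimum only by $b$. If it is nonempty, this polyhedron is the \emph{child} of $P$ with \emph{floor} $a$ and \emph{ceiling} $b$.
\item The \emph{prisms} of $P$ are the sets $\{x:x'\in\Delta,\ a(x')<x_1<b(x')\}$, where $\Delta$ is a prism of a child $P_{a,b}$. The only prism of $\R^0$ is $\R^0$.
\item Let $\vd(P)$ be the number of prisms of $P$, and let $\vd(H)$ be the sum of $\vd(C)$ over the cells $C$ of $H$.
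\end{itemize}
Thus $V_d(n)$ is the maximum of $\vd(H)$ over $|H|\le n$.
\end{defn}

This is the decomposition studied in \cite{ghms,klin,ehks}; we count its full-dimensional prisms. Unbounded cells can be clipped as follows.

\begin{lem}\label{box}
For any finite set of polyhedra in $\R^d$, there is an open axis-parallel box $D$ such that $\vd(P\cap D)=\vd(P)$ for every $P$ in the set.
\end{lem}
\begin{proof}
By induction, choose such a box $D'$ for the set of all children. Choose $R$ so that all finite floors and ceilings take values in $(-R,R)$ on $D'$, and let $D=(-R,R)\times D'$. The children of $P\cap D$ are the sets $P_{a,b}\cap D'$.
\end{proof}

\begin{fact}[Zone theorem \cite{ess}]\label{zone}
Let $H$ be a set of $n$ hyperplanes in general position in $\R^d$, and let $h$ be a hyperplane. The cells whose closures meet $h$ have $O(n^{d-1})$ faces in total. Summing over $h\in H$ gives $\sum_C N_{d-1}(C)N(C)=O(n^d)$.
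\end{fact}

\begin{fact}[\cite{seidel}]\label{simple}
A simple $d$-polytope $P$ satisfies $N(P)=O(N_{\lceil d/2\rceil}(P))$.
\end{fact}

Indeed, for a generic linear function, every vertex is the highest or lowest point of some $\lceil d/2\rceil$-face.

\begin{fact}[{\cite[Section 5.3]{grunbaum}}]\label{semi}
If a polytope $P'$ is sufficiently close to a given polytope $P$ in the Hausdorff metric, then $N_j(P')\ge N_j(P)$ for all $j$.
\end{fact}

\begin{lem}\label{tiling}
If $j$ convex polygons tile a convex polygon with $k$ sides, then they have at most $6(j+k)$ sides in total.
\end{lem}
\begin{proof}
Form a graph on the tiles and the $k$ outer sides, joining two when they share a segment. This graph is planar, so it has at most $3(j+k)$ edges. By convexity, the number of sides of a tile is at most its degree.
\end{proof}

\section{Dimension Induction}
In this section, we describe the children of a polyhedron by inequalities. The derived system below plays the role of the family $\Phi_\psi$ in the proof of \cite[Theorem 3.1]{anderson}.

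\begin{defn}
A \emph{system} on $\R^d$ is a finite indexed family $F$ of affine functions, and $P(F)$ is the set where they are all positive. A \emph{step} in $F$ is a choice of members $f^-$ and $f^+$ whose $x_1$-coefficients are positive and negative respectively. Let $\lambda^-$ and $\lambda^+$ be their zero sets. The \emph{derived system} $F'$ on $\R^{d-1}$ consists of the \emph{width} $\lambda^+-\lambda^-$ and, for every other member $f$ of $F$, the function
$$f'(x')=\begin{cases}f(\lambda^-(x'),x')&\text{if the $x_1$-coefficient of $f$ is nonnegative,}\\ f(\lambda^+(x'),x')&\text{otherwise.}\end{cases}$$
\end{defn}

\begin{lem}\label{child}
Let $F$ be a system.
\begin{enumerate}
\item If a step has $P(F')\neq\emptyset$, then $P(F')$ is the child of $P(F)$ with floor $\lambda^-$ and ceiling $\lambda^+$. No other step has this floor and ceiling.
\item If $P(F)$ is a polytope and the members of $F$ define distinct hyperplanes, then every child arises in this way.
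\item For a fixed step, $F'$ depends continuously on $F$.
\end{enumerate}
\end{lem}
\begin{proof}
Where the width is positive, $f'$ is the minimum of $f$ on the closed vertical segment from $\lambda^-$ to $\lambda^+$. So over a point of $P(F')$, this segment is the closure of a fiber of $P(F)$, and all members other than $f^\pm$ are positive on it. Hence $P(F')$ lies in the child, and the step is unique. Conversely, all members of $F'$ are nonnegative on the child, which is open. They are therefore positive there unless they vanish identically, and this is excluded in both (1) and (2). For (3), the two formulas for $f'$ agree when the $x_1$-coefficient is zero.
\end{proof}

The following is the form that the induction of \cite{cegs,anderson} takes for hyperplanes.

\begin{thm}\label{induction}
For $d\ge2$, we have $V_d(n)\le(n+2d)^2\,V_{d-1}(2n+4d)$ and $W_d(n)\le n^2\,W_{d-1}(n)$.
\end{thm}
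\begin{proof}
By Lemma \ref{box}, we may add $2d$ hyperplanes and consider only bounded cells. Fix a floor $a$ and a ceiling $b$. As $C$ varies, the children $C_{a,b}$ are distinct cells of the arrangement formed by the projections of the nonempty intersections $h\cap a$ and $h\cap b$ with the other hyperplanes $h$. This gives the first inequality. The second holds because, by Lemma \ref{child}, a child has fewer facets than its parent.
\end{proof}

For lower bounds, we iterate steps.

\begin{defn}
A \emph{run} of length $k$ in $F$ is a sequence of $k$ steps, each taken in the system derived from the previous ones, such that the last derived system is positive at some $u\in\R^{d-k}$. For each run we fix such a \emph{witness} $u$. If $\lambda_i^\pm$ are the floor and ceiling of step $i$, the \emph{cube} of the run is the compact set
$$T=\{x:(x_{k+1},\dots,x_d)=u,\ \ \lambda_i^-\le x_i\le\lambda_i^+\text{ for }1\le i\le k\},$$
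where $\lambda_i^\pm$ is evaluated at $(x_{i+1},\dots,x_d)$.
\end{defn}

\begin{lem}\label{runs}
Let $F$ be a system.
\begin{enumerate}
\item If $F$ has $K\ge1$ runs of length $k$, then $\vd(P(F))\ge K$.
\item The members of $F$ are nonnegative on the cube of any run. The run remains a run if we add to $F$ functions that are positive on its cube.
\item A run remains a run under small perturbations of $F$, and its cube varies continuously.
\end{enumerate}
\end{lem}
\begin{proof}
Parts (1) and (3) follow by iterating Lemma \ref{child}. For (2), downward induction on $i$ shows that the $i$th derived system, including its width, is nonnegative on the set defined by the conditions on $x_{i+1},\dots,x_d$ in $T$. Consequently, successively substituting floors or ceilings, starting from $u$, always gives a point of $T$. The function finally derived from an added function $f$ takes at $u$ the value of $f$ at such a point.
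\end{proof}

\section{Four-Dimensional Polytopes}
In \cite{ghms}, the vertical decomposition of a $4$-polytope is bounded by the square of its number of faces. We need to replace one factor by the number of facets. No general position is assumed in this section.

\begin{thm}\label{four}
Every polytope $Q\subseteq\R^4$ satisfies $\vd(Q)=O(N_3(Q)N_2(Q))$.
\end{thm}
\begin{proof}
Let $m=N_3(Q)$. Each child $R\subseteq\R^3$ is the interior of $\pi(A)\cap\pi(B)$, for a lower facet $A$ and an upper facet $B$. We say that $R$, and each child $S\subseteq\R^2$ of $R$, \emph{belongs} to $A$ and to $B$.

First we show that for any facet $A$ and any line $\ell\subseteq\R^2$, only $O(m)$ of the polygons $S$ belonging to $A$ have closures meeting $\ell$. Replacing $\ell$ by two nearby parallel lines, we may assume that it avoids the projections of the vertices of all the children of $Q$, and count the open polygons that it meets. At most $m$ children belong to $A$. Their traces on the plane $\R\times\ell$ tile the trace of $\pi(A)$, which has at most $m$ sides. By Lemma \ref{tiling}, these traces have $O(m)$ sides in total. If the trace of $R$ has $k$ sides, then $\ell$ meets at most $k$ children of $R$, since passing from one to the next along $\ell$ changes the lower or the upper side. This proves the claim.

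Next we show that if $S$ belongs to $A$ and $B$, then $\overline S$ meets the image in $\R^2$ of an edge of $A$ or $B$. Suppose not. Then on a convex open neighborhood $U$ of $\overline S$, the lower and upper boundaries of $\pi(A)$ are affine functions $\alpha^-<\alpha^+$, and those of $\pi(B)$ are affine functions $\beta^-<\beta^+$. Over $U$, the polytope $R$ is given by
$$\max(\alpha^-,\beta^-)<x_2<\min(\alpha^+,\beta^+).$$
So $S$ is cut out of $U$ by at most three inequalities. One compares $\alpha^-$ with $\beta^-$, one compares $\alpha^+$ with $\beta^+$, and one puts the floor below the ceiling. As $\overline S$ is a compact subset of $U$, it is a triangle with these three sides. At the vertex where the first and third are equalities, $\alpha^-=\beta^-$ equals $\alpha^+$ or $\beta^+$, a contradiction.

By Euler's formula, $\sum_A N_1(A)\le3\sum_AN_2(A)=6N_2(Q)$, with the sums taken over all facets. The two claims now show that there are $O(mN_2(Q))$ polygons $S$ in total.

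Finally, $\vd(S)$ is at most the number of sides of $S$. The children of $R$ tile $\pi(R)$, which has at most $N_1(R)\le3(N_2(A)+N_2(B))$ sides. These numbers sum to $O(mN_2(Q))$ over all pairs $A,B$, so Lemma \ref{tiling} completes the proof.
\end{proof}

\section{Five Dimensions}
\begin{thm}\label{five}
We have $V_5(n)=O(n^5\log^2n)$ and $W_5(n)=O(n^4)$.
\end{thm}

To prove this theorem, we need a zone theorem for pairs of faces that see each other vertically. Call a set of hyperplanes in $\R^5$ \emph{generic} if they are non-vertical and all the coefficients of the corresponding affine functions are algebraically independent.

\subsection{Bridges}
\begin{defn}
Let $H$ be generic.
\begin{itemize}
\item A \emph{rung} is a closed vertical segment of positive length whose relative interior lies in a cell $C$. Its \emph{type} is $(C,A,B)$, where $A$ and $B$ are the sets of all hyperplanes of $H$ through its lower and upper endpoints.
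\item For $q\in\{2,3\}$, a \emph{bridge of order $q$} is a type of some rung with $|A|=q-1$ and $|B|=1$. It \emph{involves} the hyperplanes in $A\cup B$.
\end{itemize}
\end{defn}

The rungs of a given bridge are parametrized affinely by a convex set of points $x'$. In particular, their lower endpoints form a convex set, as do their upper endpoints.

\begin{lem}\label{bridges}
If $|H|=n$, $h\notin H$, and $H\cup\{h\}$ is generic, then $O(n^4\log^2n)$ bridges of order $3$ have cells meeting $h$.
\end{lem}

We use the deletion and reinsertion method of \cite{ess,ams}. That method restricts the arrangement to the reinserted hyperplane, which here contains no vertical segments. We therefore stay in $\R^5$ and keep track of all the reinserted hyperplanes.

\begin{proof}
Let $g_1,\dots,g_t$ be further hyperplanes, with $0\le t\le3$, keeping the whole set generic. They cut $\R^5$ into $2^t$ open orthants. Call a bridge $(C,A,B)$ of $H$ \emph{shattered} if each orthant contains one of its rungs and meets $C\cap h$. Let $Z_{q,t}(n)$ be the maximum number of shattered bridges of order $q$. We must bound $Z_{3,0}(n)$.

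Fix $g\in H$. Deleting $g$ sends each shattered bridge not involving $g$ to a shattered bridge of $H\setminus\{g\}$. At most two bridges have the same image, one on each side of $g$. If there are two, then their image is shattered by $g_1,\dots,g_t,g$. Summing over $g$, we obtain for $t\le2$
$$(n-q)Z_{q,t}(n)\le n\big(Z_{q,t}(n-1)+Z_{q,t+1}(n-1)\big).$$
Dividing by $n(n-1)\cdots(n-q)$ and telescoping gives
\begin{equation}\label{rec}
Z_{q,t}(n)=O\Big(n^q+n^q\sum_{j=q}^{n-1}\frac{Z_{q,t+1}(j)}{j^q}\Big).
\end{equation}

We add to this two estimates from planarity. Let $X=g_1\cap\dots\cap g_t$. Any convex set meeting all $2^t$ orthants meets $X$. Otherwise its image in $\R^t$, under the equations of the $g_i$, would lie in a closed half-space bounded by a hyperplane through the origin, and so would miss an open orthant.

Firstly, we claim that $Z_{2,3}(n)=O(n)$. Here $X$ is a plane. If $(C,\{a\},\{b\})$ is shattered, then $C\cap X$ is a cell of the line arrangement induced on $X$, and it meets the line $h\cap X$. Also, $X$ contains a lower endpoint of some rung of this bridge and an upper endpoint of some rung. These lie on the sides of $C\cap X$ supported by $a$ and $b$. Join them by a chord. By convexity, each interior point of the chord is interior to a rung of the same bridge, so the chords of different bridges have disjoint interiors. The shattered bridges with cell $C$ are thus the edges of a simple planar graph on the sides of $C\cap X$. There are at most three times as many of them as sides, and Fact \ref{zone} in the plane $X$ proves the claim.

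Secondly, we claim that $Z_{3,2}(n)\le3Z_{2,2}(n)$. Fix $C$ and $b$, and let $Y$ be the plane $X\cap b$. For each shattered bridge $(C,\{a\},\{b\})$, let $U_a$ be the set of upper endpoints of its rungs that lie in $Y$. These are disjoint nonempty open convex subsets of $Y$. Suppose $(C,\{a,a'\},\{b\})$ is shattered. Moving its rungs slightly shows that $(C,\{a\},\{b\})$ and $(C,\{a'\},\{b\})$ are shattered too. Moreover, one of its rungs has an upper endpoint in $Y$. Near that point, $U_a$ and $U_{a'}$ are given by $a>a'$ and $a'>a$, so they share a boundary segment. The adjacency graph of the sets $U_a$ is planar, and summing over $C$ and $b$ proves the claim.

Now \eqref{rec} and the first claim give $Z_{2,2}(n)=O(n^2\log n)$. The second claim gives the same bound for $Z_{3,2}(n)$. Two more applications of \eqref{rec} give $Z_{3,1}(n)=O(n^3\log^2n)$ and $Z_{3,0}(n)=O(n^4\log^2n)$.
\end{proof}

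\subsection{Counting the Prisms}
\begin{proof}[Proof of Theorem \ref{five}]
By Lemma \ref{box} and Theorem \ref{four}, it suffices to bound
$$\Sigma(H)=\sum_{C}\ \sum_{Q\text{ a child of }C}N_3(Q)N_2(Q),$$
where $C$ ranges over the bounded cells of $H$. By Lemma \ref{child}, each such child persists and moves only slightly under a small perturbation of $H$. By Fact \ref{semi}, $\Sigma(H)$ does not decrease. So we may assume that $H$ is generic.

Fix a bounded cell $C$. As in \cite{ks}, we view its children as faces of a polytope in one more dimension. Let
$$\widetilde C=\{(s,t,x')\in\R^6: a(x')<s<t<b(x')\text{ for all floors $a$ and ceilings $b$ of }C\}.$$
This polytope is simple. Indeed, at a point of its closure with $s=t$, at most five other constraints are tight. If $i\ge1$ floors and $j\ge1$ ceilings are tight, then $x'\in\R^4$ satisfies $i+j-2$ generic equations, so $i+j\le6$. If only floors or only ceilings are tight, there are at most five.

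The child $C_{a,b}$ corresponds to the face $s=a(x')$, $t=b(x')$, and every $2$-face of $\widetilde C$ lies in $O(1)$ such faces. By Fact \ref{simple},
$$\sum_QN_2(Q)=O(N_3(\widetilde C)).$$
Each $3$-face of $\widetilde C$ is determined by its three tight constraints. If these are three floors, or three ceilings, or include $s=t$, then they determine a face of $C$. Otherwise they determine a bridge of order $3$, either in $H$ or in its reflection under $x_1\mapsto-x_1$. Writing $\br(C)$ for the number of these bridges, and using $N_3(Q)\le N_4(C)$, we get
\begin{equation}\label{cell}
\sum_QN_3(Q)N_2(Q)=O\big(N_4(C)N(C)+N_4(C)\br(C)\big).
\end{equation}
For a single cell the right side is $O(n^4)$, which bounds $W_5(n)$.

Now sum \eqref{cell} over $C$. The first term contributes $O(n^5)$ by Fact \ref{zone}. Since $N_4(C)\ge6$, the second term is at most twice the number of pairs consisting of a bridge of $C$ and a facet hyperplane $h$ of $C$ not involved in it. For fixed $h$, deleting $h$ maps these bridges at most two-to-one to bridges of $H\setminus\{h\}$ whose cells meet $h$. By Lemma \ref{bridges}, each $h$ contributes $O(n^4\log^2n)$, so $\Sigma(H)=O(n^5\log^2n)$.
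\end{proof}

\section{Six and More Dimensions}
\begin{thm}\label{tubes}
For $d\ge4$, there are sets $H$ of at most $n$ hyperplanes in general position in $\R^d$ with $\vd(H)=\Omega(n^{\lfloor3d/2\rfloor-2})$.
\end{thm}

We will find a cylinder over a polygon, cut off by $d-2$ hyperplanes, that has $\Omega(n^{\lfloor d/2\rfloor})$ prisms. An arrangement of $O(n)$ hyperplanes can contain $n^{d-2}$ translates of the relevant part.

Fix a positive integer $m$. In this section and the next, let
$$\ell_a(t)=at-\frac{a(a+1)}2$$
for integers $a$. Since $\ell_a(t)-\ell_{a-1}(t)=t-a$, the function $\ell_a$ exceeds all the other $\ell_b$ on $(a,a+1)$. At $t=a$, it ties only with $\ell_{a-1}$.

\begin{defn}
A system on $\R^d$ is a \emph{tube} if, for some affine coordinate system $(p,q,s_1,\dots,s_{d-2})$, it consists of the \emph{walls} $s_1,\dots,s_{d-2}$ and some \emph{sides} of the form $\gamma-\alpha p-\beta q$ with $\alpha,\beta>0$. Steps are still taken in the standard coordinates, whose first two we will call $y_1$ and $y_2$.
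\end{defn}

\begin{lem}\label{tubelem}
For $d\ge4$, there is a tube on $\R^d$ with $O(m)$ sides and at least $m^{\lfloor d/2\rfloor}$ runs of a common length.
\end{lem}
\begin{proof}
We will use the functions
$$g_a=y_2+Ly_1+M-\ell_a(y_1+m+2),\qquad 0\le a\le m,$$
where first $L$ and then $M$ is chosen large. They increase in both $y_1$ and $y_2$.

Suppose we are also given finitely many functions $\gamma-\alpha y_1-\beta y_2$ with $\alpha,\beta>0$. Take $\theta>\max\alpha/\beta$ and $L>m+\theta$. Then these functions and all the $g_a$ strictly decrease along the vector $(-1,\theta)$, and hence along two independent vectors close to it. So in suitable linear coordinates on the $(y_1,y_2)$-plane, they all have the form required of sides.

For $d=4$, use coordinates $(y_1,y_2,u_1,u_2)$. Take the walls $y_1+m+2-u_1$ and $u_2-y_1$, the sides $g_a$, and the sides $h_b=-y_2-\ell_b(y_1)$ for $1\le b\le m$. Let the first step choose the two walls, and let the second choose $g_a$ and $h_b$, where $1\le a,b\le m$. The resulting system consists of two widths and the functions $\ell_a(u_1)-\ell_{a'}(u_1)$ and $\ell_b(u_2)-\ell_{b'}(u_2)$, for $a'\ne a$ and $b'\ne b$. For large $M$, these are all positive at $(a+\frac12,b+\frac12)$. This gives $m^2$ runs.

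Now let $F$ be a tube on $\R^d$ with $K$ runs of length $k$. We build a tube on $\R^2\times\R^d$ with $mK$ runs of length $k+2$. Rescale $p$, $q$ and $s_1$ so that the $K$ cubes lie in the region $|p|,|q|<1$, $0\le s_1<1$. Let $y_1,y_2$ be the two new coordinates. As walls, take
$$y_1+m+2-s_1,\qquad p-y_1,\qquad q-y_2,\qquad s_2,\ \dots,\ s_{d-2}.$$
Together with $y_1$ and $y_2$, these form an affine coordinate system. As sides, take $g_0,\dots,g_m$, and $f(y_1,y_2)$ for each side $f(p,q)$ of $F$.

Let the first step choose the first two walls. This substitutes $y_1=s_1-m-2$ in each $g_b$ and $y_1=p$ in each $f$. Let the second step choose $g_a$ and $q-y_2$, where $1\le a\le m$. The derived system then consists of:
\begin{itemize}
\item the sides $f(p,q)$ and the walls $s_2,\dots,s_{d-2}$;
\item the function $s_1-a$, derived from $g_{a-1}$;
\item the functions $\ell_a(s_1)-\ell_b(s_1)$ for $b\notin\{a-1,a\}$;
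\item the widths $p-s_1+m+2$ and $q+L(s_1-m-2)+M-\ell_a(s_1)$.
\end{itemize}
The first two items form a translate of $F$. For large $M$, the others are positive on the region $|p|,|q|<1$, $a\le s_1<a+1$, which contains the translated cubes. By Lemma \ref{runs}(2), each $a$ contributes $K$ runs.

This handles even $d$. For odd $d$, take a tube on $\R^{d-1}$, add the last coordinate $x_d$ as a wall, and extend each witness by $x_d=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tubes}]
Take the tube from Lemma \ref{tubelem}, and choose $R$ so that $0\le s_j<R$ on all its cubes. Let $H$ consist of the zero sets of the sides and the hyperplanes $s_j=iR$, for $1\le j\le d-2$ and $0\le i<m$. Then $|H|=O(m)$.

For each $(i_j)\in\{0,\dots,m-1\}^{d-2}$, translate the tube by fixing $p,q$ and adding $i_jR$ to each $s_j$. The translated tube is made of hyperplanes of $H$. Each remaining hyperplane has all the translated cubes strictly on one side, so we may add its equation with the appropriate sign. By Lemma \ref{runs}, we obtain $m^{d-2}$ distinct cells with at least $m^{\lfloor d/2\rfloor}$ prisms each, and this persists when $H$ is perturbed into general position.
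\end{proof}

\section{A Single Polytope}
\begin{thm}\label{polytope}
For $d\ge7$, there are polytopes $P\subseteq\R^d$, bounded by at most $n$ hyperplanes in general position, with $\vd(P)=\Omega(n^{2d-12})$.
\end{thm}

Let $k=d-6$. By Lemma \ref{runs}, it suffices to find a system of $2km$ functions with $m^{2k}$ runs of length $k$, since we may then add a large bounding box and perturb. The rest of this section constructs such a system.

We deform a cube, in the tradition described in \cite{az}, by replacing each facet of $[0,1]^k$ with $m$ nearly parallel hyperplanes. The witness selects one of them, whose index we call a \emph{digit}. The selected hyperplane is tilted toward the next coordinate by an amount proportional to its digit. Three steps later, an affine function can measure this tilt and subtract the digit from the coordinate of the witness that selected it. That coordinate can then select another digit. Such reuse of a coordinate also underlies lower bounds on the number of linear regions of neural networks \cite{mpcb}. Two digits per step, with a delay of three steps, account for the six extra dimensions.

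\subsection{Defining the System}
Use coordinates $y_1,\dots,y_k$, followed by $u_i^s$ for $1\le i\le3$ and $s\in\{-,+\}$. Put
$$z_i^-=y_i,\qquad z_i^+=1-y_i,\qquad r_i^s=z_i^s+z_{i-2}^{-s},$$
with the convention that $z_i^\pm=0$ unless $1\le i\le k$. Let $c=2(m+1)$ and $\delta_i=\delta^{2^i}$ for a small $\delta>0$. Define affine functions $v_i^s$, for $1\le i\le k$, by
$$v_i^s=u_i^s\quad(i\le3),\qquad v_{i+3}^s=c\Big(v_i^s-\frac{4}{\delta_i}\,r_{i+2}^{-s}\Big).$$
Among the coordinates $y_j$, the function $v_i^s$ involves only those with $j<i$.

For $j\le i$, let $\sigma_j=\sigma_j(i,s)$ be $s$ if $j\equiv i\pmod 3$, and $-s$ otherwise. Our system consists of the functions
$$f_{i,a}^s=r_i^s+\delta_{i-1}\sum_{j<i}z_j^{\sigma_j}-\delta_i\,\ell_a\Big(v_i^s+\frac14z_{i+1}^s\Big),$$
for $1\le i\le k$, $s\in\{-,+\}$ and $1\le a\le m$.

Fix arbitrary digits $a_i^s\in\{1,\dots,m\}$, and write $f_i^s$ for $f_{i,a}^s$ with $a=a_i^s$. We claim that for small $\delta$, choosing $f_i^-$ and $f_i^+$ at step $i$ gives a run. There are finitely many choices of digits, so one $\delta$ will work for all of them.

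Put $\xi_i^s=1$ for $i>k$, and $\xi_i^s=a_i^s+\xi_{i+3}^s/c$ for $i\le k$. Then
\begin{equation}\label{xi}
a_i^s<\xi_i^s\le a_i^s+\tfrac12\qquad(i\le k).
\end{equation}
The witness is given by $u_i^s=\xi_i^s$. As the coefficients of the $y_j$ do not depend on $u$, we may substitute these values at the outset.

For the rest of the section, asymptotic notation refers to $\delta\to0$ with $k$ and $m$ fixed. All coefficients of $v_i^s$, including the constant term, are $O(1)$ for $i\le3$ and $O(1/\delta_{i-3})$ otherwise. So all coefficients of the last term of $f_{i,a}^s$ are $o(\delta_{i-1})$.

\subsection{The Floors and Ceilings}
We show by induction on $i$ that at each step $j\le i$, the function derived so far from $f_{i,a}^s$ has positive coefficient on $z_j^{\sigma_j}$, and that the floor ($s=-$) and ceiling ($s=+$) of step $i$ have equations
\begin{equation}\label{facet}
z_i^s=\alpha_i^s+\beta_i^s z_{i+1}^s,\qquad \alpha_i^s=o(1),\quad\beta_i^s=\delta_i\Big(\frac{a_i^s}4+o(1)\Big).
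\end{equation}

Write $f_{i,a}^s$ in the variables $z_j^{\sigma_j}$ for $j\le i$ and $z_{i+1}^s$. The coefficient of $z_j^{\sigma_j}$ is $1+o(1)$ for $j\in\{i-2,i\}$, and $\delta_{i-1}(1+o(1))$ otherwise. The constant term is $o(1)$.

If the coefficient $\kappa$ of $z_j^{\sigma_j}$ is positive at step $j<i$, then that step substitutes \eqref{facet} for $z_j^{\sigma_j}$. This changes the constant term by $o(\kappa)$ and the next coefficient by $\pm\kappa\beta_j^{\sigma_j}$. For $j\le i-3$, this change is $o(\delta_{i-1})$. For $j=i-2$, it is $o(1)$, and it is positive because $\sigma_{i-2}=\sigma_{i-1}$. For $j=i-1$, it is $o(1)$. So the coefficients stay positive, and after $i-1$ steps we are left with
$$(1+o(1))z_i^s-\frac{\delta_ia}4z_{i+1}^s+o(1).$$
Taking $a=a_i^s$ shows that step $i$ is legitimate and gives \eqref{facet}.

Every width therefore has final value $1+o(1)$, and the coordinates $y_j$ lie in $[-o(1),1+o(1)]$ on the cube $T$ bounded by these floors and ceilings. Let $T_i^s\subseteq T$ be the face on which equation \eqref{facet} holds for $z_j^{\sigma_j(i,s)}$ for every $j\le i$. Then $f_i^s$ vanishes on $T_i^s$. For $a\ne a_i^s$, the final value derived from $f_{i,a}^s$ is its value at some point of $T_i^s$. It remains to show that this value is positive.

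\subsection{Reading the Digits}
Let $y\in T_i^s$, and let $1\le j\le i-3$ with $j\equiv i\pmod3$. In coordinates $j,j+1,j+2$, the point $y$ lies on the sides $s,-s,-s$ of $T$. Let $\tilde y$ be the point of $T_{j+2}^{-s}$ that agrees with $y$ from coordinate $j+2$ onward. In the same three coordinates, $\tilde y$ lies on the sides $s,s,-s$.

Since $f_{j+2}^{-s}(\tilde y)=0$, we have $r_{j+2}^{-s}(\tilde y)=O(\delta_{j+1})=o(\delta_j)$. By \eqref{facet},
$$r_{j+2}^{-s}(y)-r_{j+2}^{-s}(\tilde y)=z_j^s(y)-z_j^s(\tilde y)=\beta_j^s\big(z_{j+1}^s(y)-z_{j+1}^s(\tilde y)\big)=\beta_j^s(1+o(1)).$$
Hence $4r_{j+2}^{-s}(y)/\delta_j=a_j^s+o(1)$, and so
$$v_{j+3}^s(y)=c\big(v_j^s(y)-a_j^s\big)+o(1).$$
Up to the error term, this is the recursion satisfied by the $\xi_j^s$, and the initial values agree. Thus $v_i^s(y)=\xi_i^s+o(1)$.

By \eqref{xi}, for small $\delta$ the number $\tau=v_i^s(y)+\frac14z_{i+1}^s(y)$ lies in $(a_i^s,a_i^s+1)$. So for $a\ne a_i^s$,
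$$f_{i,a}^s(y)=f_{i,a}^s(y)-f_i^s(y)=\delta_i\big(\ell_{a_i^s}(\tau)-\ell_a(\tau)\big)>0.$$
Every choice of digits therefore gives a run, which proves Theorem \ref{polytope}. \qed

\section{Changing Coordinates}\label{coords}
In applications, one is usually free to choose the coordinates before decomposing. This does not help in the worst case.

\begin{prop}
Each lower bound in Theorems \ref{tubes} and \ref{polytope} holds for $\vd(gH^*)$ simultaneously for all $g\in\mathrm{GL}_d(\R)$, where $H^*$ is a single set of $O(n)$ hyperplanes.
\end{prop}
\begin{proof}
Let $H$ be one of our arrangements, with $K$ runs in total over its cells, and let $B$ be an open ball containing their cubes. By Lemma \ref{runs}(3), for all matrices $E$ in a neighborhood $\mathcal N$ of the identity, these runs persist in $EH$ with cubes inside $EB$.

By Gaussian elimination from the last row upward, pivoting on a largest entry in each row, any $g$ can be written as $UL\rho$. Here $U$ is upper triangular, $L$ is lower unitriangular with entries in $[-1,1]$, and $\rho$ is a permutation matrix. Let $D=\operatorname{diag}(R,R^2,\dots,R^d)$, with $R$ so large that $D^{-1}LD\in\mathcal N$ for all such $L$.

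Let $H^*$ be a union of translates of the $d!$ arrangements $\rho^{-1}DH$. We place them far apart along a direction parallel to none of their hyperplanes, so that no hyperplane of one copy meets the image of $B$ in another. Given $g=UL\rho$, we have
$$g\rho^{-1}D=(UD)(D^{-1}LD).$$
Translations and invertible upper triangular maps preserve vertical decompositions. So the copy indexed by $\rho$ contributes at least $K$ prisms to $gH^*$, by Lemma \ref{runs}.
\end{proof}

\begin{problem}
Determine the exponent of $V_d(n)$ for $d\ge7$. In the first open case, $d=7$, it lies between $8$ and $9$.
\end{problem}

\end{document}
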